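\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Collapse and rigidity of submetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two-sided curvature bounds pass uniformly to the base of a transnormal submetry, wherever the base is close to a Euclidean ball of any dimension. As applications, we extend the almost flat manifold theorem to submetries and classify equidistant decompositions of Euclidean spaces into connected manifolds in terms of those of spheres.
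\end{abstract}

\maketitle

\section{Introduction}

\subsection{Subject of the paper}
A map $P:M\to Y$ is a \emph{submetry} if $P(B_r(p))=B_r(P(p))$ for all $p$ and $r$. Throughout, $M$ is a complete, connected, smooth Riemannian manifold. The submetry is \emph{transnormal} if all of its fibers are manifolds. Riemannian submersions, quotient maps of closed groups of isometries and singular Riemannian foliations with closed leaves have this property. So does every submetry whose base has no boundary, \cite[Theorem 1.8]{KL}.

Kapovitch and Lytchak \cite{KL} showed that the base $Y$ is stratified by Riemannian manifolds, and asked whether the strata have curvature locally bounded from both sides. Lytchak \cite{Ly-reg} confirmed this, and Lytchak and Wilking \cite{LW} proved that the strata are smooth. These theorems concern one submetry at a time.

We study the class of all transnormal submetries of $n$-manifolds with $|\sec|\leq 1$. Their bases have curvature at least $-1$, and they can collapse even if $M$ is fixed. There is no common upper curvature bound: the quotient of $\R^3$ by a one-parameter group of screw motions is a surface whose curvature at the tip can be arbitrarily large. Nevertheless, we show that over the regular part of the limit these spaces can only collapse with bounded curvature.

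\subsection{Main results}
Our main result is an $\epsilon$-regularity theorem. It assumes no lower bound on any volume or injectivity radius.

\begin{thm}\label{thm: main}
For every $n$ there exist $\epsilon,C>0$ with the following property. Let $P:M\to Y$ be a transnormal submetry, where $\dim M=n$ and $|\sec_M|\leq 1$. Let $y\in Y$ and $0<r\leq 1$. Assume that, for some $0\leq j\leq n$, the ball $B_r(y)$ has pointed Gromov--Hausdorff distance at most $\epsilon r$ from the ball $B_r(0)\subset\R^j$.

Then $B_{r/2}(y)$ is a smooth Riemannian orbifold with
$$-1\leq \sec\leq C\cdot r^{-2}\,.$$
If the fibers of $P$ are connected, then all fibers over $B_{r/2}(y)$ have dimension $n-\dim Y$.
\end{thm}

The number $j$ may be smaller than $\dim Y$. In this case the result seems to be new even for smooth Riemannian submersions.

\begin{cor}\label{cor: limit}
Let $P_i:M_i\to Y_i$ be transnormal submetries with $\dim M_i=n$ and $|\sec_{M_i}|\leq 1$. Assume that $(Y_i,y_i)$ converges to $(X,x)$, and that $T_xX$ is a Euclidean space. Then, for some $s>0$ and all large $i$, the balls $B_s(y_i)$ are Riemannian orbifolds with uniformly bounded curvature.
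\end{cor}

For instance, if $X$ and the $Y_i$ are closed Riemannian manifolds, then Fukaya's theorem \cite{Fu} applies, and $Y_i$ fibers over $X$ with infranil fibers for large $i$.

The case $j=0$ extends Gromov's theorem on almost flat manifolds \cite{Gr}, which concerns $P=\mathrm{id}$. An \emph{infranil orbifold} is a compact quotient $N/\Gamma$, where $N$ is a simply connected nilpotent Lie group and $\Gamma\subset N\rtimes\operatorname{Aut}(N)$ contains a lattice of $N$ with finite index.

\begin{thm}\label{thm: flat}
For every $n$ there exists $\epsilon_n>0$ with the following property. Let $P:M\to Y$ be a transnormal submetry with $\dim M=n$, $|\sec_M|\leq 1$ and $\diam Y\leq\epsilon_n$. Then $Y$ is a Riemannian orbifold diffeomorphic to an infranil orbifold $N/\Gamma$. If the fibers of $P$ are connected, then $\Gamma$ is a quotient of $\pi_1(M)$.
\end{thm}

\begin{cor}\label{cor: gap}
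Let $M$ be $n$-dimensional, with $|\sec_M|\leq 1$ and finite fundamental group. If $P:M\to Y$ is a transnormal submetry with connected fibers, then $Y$ is a point or $\diam Y>\epsilon_n$.
\end{cor}

For group actions on round spheres, a diameter gap depending on the dimension is due to Greenwald \cite{Gre}, and one independent of the dimension to Gorodski, Lange, Lytchak and Mendes \cite{GLLM}. See \cite{CDZ} for actions on other symmetric spaces. For singular Riemannian foliations of spheres, the case of codimension one is contained in M\"unzner's work \cite{Mu}, and we know of no published bound in higher codimension.

Both assumptions on the fibers are needed in Corollary \ref{cor: gap}. The latitude function of $\mathbb S^2$ can be folded onto arbitrarily short intervals. There are also non-transnormal submetries with connected fibers from $\mathbb S^2$ onto such intervals, \cite{Su}.

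Finally, we determine the transnormal submetries of Euclidean space with connected fibers. A \emph{conical} submetry $Q:\R^d\to C(\Sigma)$ is the Euclidean cone over a submetry $\mathbb S^{d-1}\to\Sigma$.

\begin{thm}\label{thm: euclid}
Let $P:\R^n\to Y$ be a transnormal submetry with connected fibers. Then there exist an isometric splitting $\R^n=\R^k\times\R^d$, a conical transnormal submetry $Q:\R^d\to C(\Sigma)$ with connected fibers and a continuous homomorphism $\rho:\R^k\to\operatorname{Isom}(\Sigma)$, such that the fibers of $P$ are the level sets of
\begin{equation}\label{eq: screw}
(x,v)\mapsto \rho(x)\cdot Q(v)\,.
\end{equation}
Conversely, any such $Q$ and $\rho$ define a transnormal submetry with connected fibers.
\end{thm}

If all fibers have the same dimension, then $Q$ is the identity and the fibers are the orbits of a group of screw motions. This is the theorem of Gromoll and Walschap \cite{GW}, completed in \cite{SW}; we obtain an independent proof. The singular case was taken up by Boltner \cite{Bo}. He found an affine leaf, proved homogeneity under additional assumptions and constructed inhomogeneous examples of the form \eqref{eq: screw}. Theorem \ref{thm: euclid} shows that every example has this form.

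\subsection{Questions}
Our proofs need horizontal geodesics to remain horizontal. They leave the following open.

\begin{quest}
Does the first statement of Theorem \ref{thm: main} hold for submetries which are not transnormal?
\end{quest}

Theorem \ref{thm: euclid} does not classify submetries of spheres, and all our constants depend on $n$.

\begin{quest}
For round spheres, can $\epsilon_n$ in Corollary \ref{cor: gap} be chosen independently of $n$?
\end{quest}

\subsection{Structure of the paper}
In Section \ref{sec: prel} we compute the Jacobian of the geodesic flow on the horizontal bundle. In Section \ref{sec: weak} we combine it with a count of focal points and bound the fundamental tensors of $P$ outside a small set. Such counts go back to Lytchak \cite{Ly-jac}, and the Liouville measure of the base was used for foliations in \cite{LT}.

In Section \ref{sec: chart} we show that a bound at a single point yields an orbifold chart of definite size. Here we use an idea of \cite{LW}: the metric of the base can be recovered from second order data at one point. Theorem \ref{thm: main} is proved in Section \ref{sec: main} by locating such points in thin slabs, and Theorem \ref{thm: flat} follows in Section \ref{sec: small}. In Section \ref{sec: euclid} we prove Theorem \ref{thm: euclid} using the recurrence of a unipotent map.

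\section{Preliminaries and basics}\label{sec: prel}

\subsection{Notation and known facts}
From now on $P:M\to Y$ is a transnormal submetry, $n=\dim M$, $m=\dim Y$ and $l=n-m$. The letters $c,C$ denote positive constants which depend only on $n$. A subset of $M$ is \emph{saturated} if it is a union of fibers, and a function is \emph{basic} if it is constant on fibers. Geodesics need not be minimizing. We write $\gamma_\xi$ for the geodesic with initial vector $\xi$ and $\Phi_t$ for the geodesic flow.

We use the following results of \cite{KL}.

\begin{enumerate}
\item[(P1)] Lower curvature bounds pass from $M$ to $Y$. The set $Y_{reg}$ of points with Euclidean tangent cone is open and dense, and it contains the interior of every minimizing geodesic which meets it. The set $M_{reg}=P^{-1}(Y_{reg})$ has full measure, and $P:M_{reg}\to Y_{reg}$ is a $\mathcal C^{1,1}$ Riemannian submersion. Charts on $Y_{reg}$ are given by distance functions. See \cite[Sections 3 and 10]{KL}.

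\item[(P2)] The fibers are $\mathcal C^{1,1}$ submanifolds. Let $V_p$ and $H_p$ be the tangent and the normal space of the fiber at $p$; their elements are called \emph{vertical} and \emph{horizontal}. We have $\dim V_p\leq l$. The differential $D_pP:T_pM\to T_{P(p)}Y$ is a transnormal submetry. It factors through the orthogonal projection to $H_p$, preserves norms on $H_p$ and varies continuously along each fiber. See \cite[Proposition 5.4, Lemma 8.2, Corollary 8.4, Proposition 12.5]{KL}.

\item[(P3)] If $\xi$ is horizontal, so is $\Phi_t(\xi)$ for all $t$, and $P\circ\gamma_\xi$ is initially minimizing. If $\xi,\xi'$ are horizontal and $DP(\xi)=DP(\xi')$, then $P\circ\gamma_\xi=P\circ\gamma_{\xi'}$ on $\R$. See \cite[Propositions 7.3, 12.5, 12.7]{KL}.
\end{enumerate}

We also use a theorem of Lange \cite{La}.

\begin{enumerate}
\item[(P4)] Let $E$ be a local submetry with discrete fibers from a smooth Riemannian manifold to a length space. Then the image of $E$ is a smooth Riemannian orbifold, and $E$ is locally an orbifold chart. If the manifold is complete, $E$ is an orbifold covering.
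\end{enumerate}

\subsection{Holonomy fields}
Fix a countable atlas of $Y_{reg}$. Composing a chart with $P$ gives basic $\mathcal C^{1,1}$ functions $f_1,\dots,f_m$. We call $p\in M_{reg}$ \emph{typical} if, for all these charts, the $df_a$ are differentiable at $p$. Almost all points are typical, and the Hessians $\nabla^2f_a$ are symmetric at such points.

A vector $\xi=\sum c_a\nabla f_a(p)\in H_p$ extends along its fiber to the field $\hat\xi=\sum c_a\nabla f_a$, on which $DP$ is constant. For typical $p$ we set
$$W_\xi:V_p\to T_pM,\qquad W_\xi(u)=\nabla_u\hat\xi\,.$$
This map is linear in $\xi$. Up to sign, its vertical part is the shape operator of the fiber and its horizontal part is the O'Neill tensor. We write $|W|(p)$ for the maximum of the operator norms $\|W_\xi\|$ over $\xi\in H_p$, $|\xi|\leq 1$.

Let $\I_\xi$ be the $l$-dimensional space of Jacobi fields along $\gamma_\xi$ with $J(0)\in V_p$ and $J'(0)=W_\xi J(0)$. It is isotropic for the symplectic form $\omega(J_1,J_2)=\langle J_1',J_2\rangle-\langle J_1,J_2'\rangle$. Its elements are the variation fields of the geodesics starting in the directions $\hat\xi$. By (P3) all these geodesics have the same projection. Hence $J(t)$ is vertical for all $t$ and all $J\in\I_\xi$, and
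\begin{equation}\label{eq: hol}
J'(t)=W_{\Phi_t(\xi)}J(t)\quad\text{whenever $\gamma_\xi(t)$ is typical.}
\end{equation}
At such times $J\mapsto J(t)$ is therefore an isomorphism onto $V_{\gamma_\xi(t)}$. We set
$$\mathfrak j_\xi(t)=|J_1(t)\wedge\dots\wedge J_l(t)|\,,$$
where $J_1,\dots,J_l\in\I_\xi$ are orthonormal at time $0$.

\subsection{The horizontal geodesic flow}
Let $\Hh\subset TM$ be the bundle of horizontal vectors over $M_{reg}$. It is a Lipschitz submanifold. Let $\mu$ be the measure on $\Hh$ given by the volume of $M$ and the Lebesgue measures of the spaces $H_p$.

\begin{lem}\label{lem: jac}
For every $t$, the map $\Phi_t$ restricts to a locally biLipschitz bijection between two open subsets of full measure in $\Hh$. For measurable $\mathcal E\subset\Hh$,
$$\mu(\Phi_t(\mathcal E)\cap\Hh)=\int_{\mathcal E}\mathfrak j_\xi(t)\,d\mu(\xi)\,.$$
\end{lem}

\begin{proof}
The normal exponential map of a regular fiber is locally Lipschitz. Over points at which the fiber is twice differentiable, it is differentiable and has only isolated critical points on each ray. By the area formula, preimages of null sets are null sets. Thus, for fixed $t$, the point $\gamma_\xi(t)=\exp(t\xi)$ is typical for almost all $\xi\in\Hh$. With (P3), this proves the first claim.

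Let $\xi$ lie over a typical point. In the parametrization $(p,c)\mapsto\sum c_a\nabla f_a(p)$ of $\Hh$, the tangent vectors at $\xi$ are the initial conditions
$$\Big(w,\ \sum\dot c_a\nabla f_a+\sum c_a\nabla_w\nabla f_a\Big),\qquad w\in T_pM,\ \dot c\in\R^m\,.$$
Since the Hessians are symmetric,
\begin{equation}\label{eq: omega}
\omega|_{T_\xi\Hh}=\sum dc_a\wedge df_a\,.
\end{equation}
The kernel of this form is $\I_\xi$. Put $\delta=|\nabla f_1\wedge\dots\wedge\nabla f_m|$. The Lebesgue measure of $H_p$ is $\delta\,dc$, and the volume of $M$ is the product of $\delta^{-1}df$ with the volume of $V_p$. Hence the density of $\mu$ is the product of the volume of $V_p\cong\I_\xi$ with the symplectic volume of $T_\xi\Hh/\I_\xi$.

If $\gamma_\xi(t)$ is typical too, then $d\Phi_t$ maps $T_\xi\Hh$ onto $T_{\Phi_t(\xi)}\Hh$ and preserves $\omega$. Its Jacobian is $\mathfrak j_\xi(t)$ on the kernel and $1$ on the quotient. The area formula finishes the proof.
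\end{proof}

\section{A weak estimate for the fundamental tensors}\label{sec: weak}

\subsection{Isotropic spaces of Jacobi fields}
The count of focal times in the next proof is well known, compare \cite{Ly-jac}.

\begin{lem}\label{lem: ode}
Let $R(t)$, $t\in\R$, be a measurable family of symmetric endomorphisms of $\R^n$ with $\|R\|\leq1$. Let $\I$ be an isotropic space of solutions of $J''+RJ=0$, with basis $J_1,\dots,J_l$.
\begin{enumerate}
\item For $\lambda>0$, the set of $t\in[0,1]$ such that $|J'(t)|>\lambda|J(t)|$ for some $J\in\I$ has measure at most $4n/\lambda$.
\item We have $\int_0^1|J_1\wedge\dots\wedge J_l|\,dt\geq c\cdot|J_1(0)\wedge\dots\wedge J_l(0)|$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a Lagrangian $\mathcal L\supset\I$. Call $t$ \emph{focal} if a non-zero element of $\mathcal L$ vanishes at $t$. We claim that $[-1,2]$ contains at most $n$ focal times.

Otherwise, take focal times $t_0<\dots<t_n$ in this interval, with corresponding fields $K_0,\dots,K_n\in\mathcal L$, and fix $b\in(2,\pi-1)$. Let $Z_a$ be equal to $0$ on $[-1,t_a]$ and to $K_a$ on $[t_a,b]$. The $Z_a$ are linearly independent, so some combination $Z\neq0$ vanishes at $b$. Since $\mathcal L$ is Lagrangian, integration by parts gives
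$$\int_{-1}^b|Z'|^2-\langle RZ,Z\rangle=\langle Z'(b),Z(b)\rangle=0\,.$$
This contradicts Wirtinger's inequality, since $b+1<\pi$.

In (1) we may assume $\lambda\geq2$. At non-focal times $J'=SJ$ for all $J\in\mathcal L$, where $S$ is symmetric and $S'+S^2+R=0$. If $\|S(t)\|>\lambda$, then by Riccati comparison there is a focal time at distance at most $\operatorname{arcoth}\lambda\leq2/\lambda$ from $t$. This proves (1).

Statement (2) does not depend on the basis. We choose it orthonormal for $|J(0)|^2+|J'(0)|^2$, and it suffices to bound the integral from below. Assume that it tends to $0$ along a sequence. After passing to a subsequence, the families $R$ converge weakly and the bases converge in $\mathcal C^1$ on compact intervals. In the limit we obtain an $l$-dimensional isotropic space with $J_1\wedge\dots\wedge J_l=0$ on $[0,1]$. Then all times in $[0,1]$ are focal, which is impossible.
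\end{proof}

\subsection{The estimate}

\begin{prop}\label{prop: weak}
Assume $|\sec_M|\leq1$. Let $\mathcal S,\mathcal S'\subset\Hh$ be measurable sets of vectors of norm at most $1$. Assume that, for every $t\in[0,1]$, we have $\Phi_t(\xi)\in\mathcal S'$ for almost all $\xi\in\mathcal S$. Then, for all $\lambda>0$,
$$\mu\big(\{\xi\in\mathcal S:\|W_\xi\|>\lambda\}\big)\leq\frac C\lambda\cdot\mu(\mathcal S')\,.$$
\end{prop}

\begin{proof}
Let $\mathcal E$ be the set on the left; it consists of vectors over typical points. Lemma \ref{lem: ode}(2), Lemma \ref{lem: jac} and Fubini's theorem give
$$c\,\mu(\mathcal E)\leq\int_0^1\mu(\Phi_t(\mathcal E)\cap\Hh)\,dt=\int_{\mathcal S'}\big|\{t\in[0,1]:\Phi_{-t}(\zeta)\in\mathcal E\}\big|\,d\mu(\zeta)\,.$$
By \eqref{eq: hol} and Lemma \ref{lem: ode}(1), applied to $\I_\zeta$ with time reversed, the last integrand is at most $4n/\lambda$ almost everywhere.
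\end{proof}

\section{Orbifold charts of definite size}\label{sec: chart}

\begin{prop}\label{prop: chart}
For $\Lambda\geq1$ and $\delta>0$ there exists $s=s(n,\Lambda,\delta)\in(0,\delta)$ with the following property. Assume $|\sec_M|\leq1$, and let $p$ be a typical point with $|W|(p)\leq\Lambda$. Then the ball $B=B_s(0)\subset H_p$ carries a smooth Riemannian metric $\hat g$ such that:
\begin{enumerate}
\item $\hat g$ is $(1+\delta)$-biLipschitz to the Euclidean metric, has curvature at least $-1$, and the radial lines are geodesics.
\item $E=P\circ\exp_p:(B,\hat g)\to Y$ is a local submetry. Its image is a smooth Riemannian orbifold, and $E$ is locally an orbifold chart. Moreover, $\dim V_q=l$ for all $q\in\exp_p(B)$.
\item Along every unit speed orbifold geodesic $\gamma$ of length less than $s$ starting at $P(p)$, we have $\Ric(\gamma',\gamma')\leq13n\Lambda^2$.
\end{enumerate}
\end{prop}

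\begin{proof}
Write $\sigma=\exp_p|_B$. For $h\in B$ consider the linear map
$$V_p\to V_{\sigma(h)},\qquad J(0)\mapsto J(1),\quad J\in\I_h\,.$$
As a map into $T_{\sigma(h)}M$, it depends smoothly on $h$, because $W_h$ is linear in $h$. By the Jacobi equation, it differs from parallel transport by at most $C\Lambda s$. Thus it is injective for small $s$, and by (P2) its image is all of $V_{\sigma(h)}$. Hence the spaces $V_{\sigma(h)}$ have dimension $l$ and depend smoothly on $h$.

Define $\hat g_h(a,a)$ as the squared norm of the horizontal part of $d\sigma_h(a)$. This tensor is smooth. Since $d\sigma_h$ differs from parallel transport by at most $Cs^2$, it is a metric with the stated biLipschitz bound, if $s$ is small. The image of the radial direction is horizontal. Therefore $\hat g$ inherits the Gauss lemma from $M$, and the radial lines are geodesics.

By (P2), the differential $D_hE=D_{\sigma(h)}P\circ d\sigma_h$ is a norm-preserving submetry from $(T_hB,\hat g)$ to $T_{E(h)}Y$. Hence $E$ preserves lengths of curves and has discrete fibers. Moreover, for $z\in Y$, the function $d_z\circ E$ decreases with unit speed in some direction at each point where it is positive.

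Let $\bar B_t(h)\subset B$ be compact and $d(z,E(h))<\tau t$, with $\tau<1$. The function $d_z\circ E+\tau d_h$ attains its minimum on $\bar B_t(h)$ at an interior point. By the last observation, this point is sent to $z$. Thus $E$ is a local submetry, and (P4) proves (2). On the dense open set $E^{-1}(Y_{reg})$ the map $E$ is a local isometry, so (P1) completes the proof of (1).

The geodesics in (3) are the images of radial lines $t\mapsto t\xi$, $|\xi|=1$. For $a\in H_p\cap\xi^\perp$, let $J_a$ be the Jacobi field along $\gamma_\xi$ with $J_a(0)=0$ and $J_a'(0)=a$. Together with $\I_\xi$, these fields span a Lagrangian of normal Jacobi fields. By Wilking's transversal Jacobi equation, \cite{Wi}, \cite[Section 3.5]{LW}, their horizontal parts $\tilde J_a$ solve a Jacobi equation with the symmetric operator
$$\tilde R=R^{hor}+3AA^*\,.$$
Here $R^{hor}$ is the horizontal block of the Jacobi operator of $M$, and $A$ sends $J(t)$ to the horizontal part of $J'(t)$, for $J\in\I_\xi$. For small $s$ we have $\|A\|\leq2\Lambda$ on $[0,s)$. Thus $\tr\tilde R\leq13n\Lambda^2$.

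By the definition of $\hat g$, the fields $\tilde J_a$ and the $\hat g$-Jacobi fields $t\mapsto ta$ have the same Gram matrix $G(t)$. Both families vanish at $0$, so both have symmetric Riccati operators, represented by $S=\frac12G^{-1}G'$. Therefore
$$\Ric_{\hat g}(\partial_t,\partial_t)=-\tr S'-\tr S^2=\tr\tilde R\,.\qedhere$$
\end{proof}

\section{Regularity of the base}\label{sec: main}

\subsection{Setting}\label{subsec: setting}
In this section we consider transnormal submetries $P_i:M_i\to Y_i$ of $n$-manifolds and points $y_i\in Y_i$ such that
\begin{equation}\label{eq: setting}
\sup|\sec_{M_i}|\to0\qquad\text{and}\qquad(Y_i,y_i)\to(\R^j,0)\,.
\end{equation}
We usually drop the index $i$, and write $o(1)$ for quantities which tend to $0$ uniformly as $i\to\infty$. Fix $x\in P^{-1}(y)$.

Let $R_i\to\infty$ sufficiently slowly. For $1\leq a\leq j$, choose points $z_a^\pm\in Y$ corresponding to $\pm R_ie_a\in\R^j$, and set
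$$u_a^\pm=d_{P^{-1}(z_a^\pm)}-d(z_a^\pm,y),\qquad u=(u_1^+,\dots,u_j^+):M\to\R^j\,.$$
These functions are basic. On any ball of fixed radius around $x$ they are semiconcave, and
\begin{gather}
\nabla^2u_a^\pm\leq o(1),\qquad d(P(q),y)\leq|u(q)|+o(1),\label{eq: u1}\\
|\nabla u_a^++\nabla u_a^-|=o(1),\qquad\langle\nabla u_a^+,\nabla u_b^+\rangle=\delta_{ab}+o(1)\,.\label{eq: u2}
\end{gather}
Here \eqref{eq: u1} follows from Hessian comparison and \eqref{eq: setting}. Statement \eqref{eq: u2} holds wherever the gradients exist. Indeed, the $z_a^\pm$ form a strainer in the sense of \cite{BGP}, and angles between horizontal vectors are not smaller than the angles between their projections. Hence the angle between $\nabla u_a^+$ and $\nabla u_a^-$ is $\pi-o(1)$, and all other angles are at least $\frac\pi2-o(1)$.

\subsection{Points with bounded fundamental tensors}

\begin{prop}\label{prop: good}
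There is $\Lambda=\Lambda(n)\geq1$ with the following property. Assume \eqref{eq: setting} and let $0<\eta<1$. Then, for all large $i$, there exists a typical point $p\in M_i$ with $|W|(p)\leq\Lambda$ and $d(P_i(p),y_i)\leq2\eta$.
\end{prop}

\begin{proof}
Fix an integer $N=N(n,\eta)$ with $2(\sqrt n\,N3^N/\eta)^n\leq4^{n(N-1)}$. For $1\leq\nu\leq N$, put $\eta_\nu=3^{\nu-N}\eta$ and consider the slab
$$S_\nu=\{q\in\bar B_\nu(x):|u(q)|\leq\eta_\nu\}\,.$$
The set $S_1$ contains the ball of radius $\eta_1/\sqrt n$ around $x$. By the Bishop--Gromov inequality, $\vol S_N\leq4^{n(N-1)}\vol S_1$ for large $i$. Thus we find $\nu<N$ with
\begin{equation}\label{eq: doubling}
\vol S_{\nu+1}\leq4^n\vol S_\nu\,.
\end{equation}
By \eqref{eq: u1}, it suffices to find a typical $p\in S_\nu$ with $|W|(p)\leq\Lambda$.

\emph{Directions along the slab.} At points $q\in S_\nu\cap M_{reg}$ where all $u_a^\pm$ are differentiable, set
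$$K_q=\{\xi\in H_q:|\xi|\leq1,\ |du(\xi)|\leq\eta_\nu\}\,.$$
Let $\mathcal S_\nu\subset\Hh$ be the union of these sets, and define $\mathcal S_{\nu+1}$ in the same way. The gradients $\nabla u_a^+$ are horizontal and almost orthonormal. Hence the volume of $K_q$ lies between $c\,\eta_\nu^j$ and $C\eta_\nu^j$, and \eqref{eq: doubling} gives $\mu(\mathcal S_{\nu+1})\leq C\eta_\nu^j\vol S_\nu$.

Let $\xi\in\mathcal S_\nu$. By \eqref{eq: u1}, the derivatives of $u_a^\pm\circ\gamma_\xi$ increase at most by $o(1)$ on $[0,1]$. By \eqref{eq: u2}, their sum is $o(1)$. So they are constant up to $o(1)$. It follows that, for $t\in[0,1]$,
$$|u(\gamma_\xi(t))|\leq2\eta_\nu+o(1),\qquad|du(\Phi_t(\xi))|\leq\eta_\nu+o(1)\,,$$
whenever the last expression is defined. Hence, for large $i$, Proposition \ref{prop: weak} applies to $\mathcal S_\nu$ and $\mathcal S_{\nu+1}$. We obtain $\lambda=\lambda(n)$ with the following property. For all $q$ in a subset of $S_\nu$ of relative volume at least $\frac34$, the inequality $\|W_\xi\|\leq\lambda$ holds on at least half of $K_q$.

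For such $q$, let $\lambda_0$ be the maximum of the seminorm $\|W_\xi\|$ on the symmetric convex body $K_q$, and suppose $\lambda_0>0$. Choose a linear function $\phi$ with $|\phi(\xi)|\leq\|W_\xi\|$ and $\max_{K_q}\phi=\lambda_0$. Among the sections of $K_q$ by level sets of $\phi$ the central one is the largest, and $K_q$ contains a double cone over it. Thus $\{|\phi|\leq\lambda\}$ has relative volume at most $m\lambda/\lambda_0$ in $K_q$. We deduce $\lambda_0\leq2m\lambda$, and hence
\begin{equation}\label{eq: along}
\|W_\xi\|\leq2n\lambda\,|\xi|\qquad\text{for all }\xi\in H_q\cap\ker du\,.
\end{equation}

\emph{Directions across the slab.} Put $\psi=\sum_a(u_a^++u_a^-)$. By \eqref{eq: u1} and \eqref{eq: u2}, there is $\tau=o(1)$ such that, on $B_{N+1}(x)$, we have $|\nabla\psi|\leq\tau$ and $\tau\vol-\Delta\psi$ is a non-negative measure. The function
$$\chi=\min\{1,\ (\nu+1-d_x)_+,\ (3-|u|/\eta_\nu)_+\}$$
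equals $1$ on $S_\nu$, is supported in $S_{\nu+1}$ and has Lipschitz constant bounded independently of $i$. Therefore
$$\int\chi\,d(\tau\vol-\Delta\psi)=\int\big(\tau\chi+\langle\nabla\chi,\nabla\psi\rangle\big)\,d\vol=o(1)\cdot\vol S_\nu\,.$$
So, for large $i$, the pointwise Laplacian of $\psi$ is at least $-\frac12$ on a subset of $S_\nu$ of relative volume at least $\frac34$. On this subset $\|\nabla^2u_a^+\|\leq1$, by \eqref{eq: u1}.

By Alexandrov's theorem, at almost every $q$, every selection of the superdifferential of $u_a^+$ is differentiable, with derivative $\nabla^2u_a^+(q)$. Let $\xi=\nabla u_a^+(q)$. By (P3), the geodesics in the directions $-\hat\xi$ are shortest curves to $P^{-1}(z_a^+)$. Thus $\hat\xi$ is such a selection along the fiber through $q$. Hence, at almost every point of our subset,
\begin{equation}\label{eq: across}
\|W_{\nabla u_a^+}\|\leq1\qquad\text{for }a=1,\dots,j\,.
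\end{equation}

Some typical point of $S_\nu$ satisfies both \eqref{eq: along} and \eqref{eq: across}. Since $W_\xi$ is linear in $\xi$, this proves the proposition.
\end{proof}

\subsection{The curvature bound}

\begin{prop}\label{prop: bound}
Assume \eqref{eq: setting}. Then, for all large $i$, a neighborhood of $y_i$ is a smooth Riemannian orbifold, with sectional curvatures at most $C(n)$ at $y_i$. Moreover, $P_i^{-1}(y_i)$ has a component of dimension $n-\dim Y_i$.
\end{prop}

\begin{proof}
Let $G\subset Y$ be the image of the set of typical points with $|W|\leq\Lambda$. Condition \eqref{eq: setting} persists if the points $y_i$ are moved by a bounded distance. Thus, by Proposition \ref{prop: good}, every point of $B_1(y)$ has distance $o(1)$ from $G$.

Fix a small $\delta=\delta(n)$ and let $s$ be given by Proposition \ref{prop: chart}. We apply that proposition at a typical point $p$ with $|W|(p)\leq\Lambda$ and $d(P(p),y)=o(1)$, and obtain $E:(B,\hat g)\to Y$. Since $E$ is a local submetry, there is $h\in B$ with $|h|=o(1)$ and $E(h)=y$. This proves everything but the curvature bound.

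Let $e_1,\dots,e_m$ be an orthonormal basis of $H_p$. Again since $E$ is a local submetry, we find points $h_a^\pm\in E^{-1}(G)$ at distance $o(1)$ from $\pm\frac s{100}e_a$. Connect $h$ with $h_a^\pm$ by minimizing $\hat g$-geodesics, and let $v_a^\pm$ be their unit initial vectors. These geodesics lie well inside $B$. The metric $\hat g$ has curvature at least $-1$ and is $(1+\delta)$-biLipschitz to the Euclidean one. Hence Toponogov's theorem shows, for small $\delta$ and large $i$, that $v_a^+$ and $v_a^-$ are almost opposite and that
$$|\langle v_a^+,v_b^+\rangle|\leq\frac1{2n}\qquad\text{for }a\neq b\,.$$

Traversed backwards, the geodesic from $h$ to $h_a^+$ projects to an orbifold geodesic of length less than $s$ which starts in $G$. Proposition \ref{prop: chart}(3), applied at this starting point, gives
$$\Ric_{\hat g}(v_a^+,v_a^+)\leq13n\Lambda^2\,.$$
The form $\Ric_{\hat g}+(m-1)\hat g$ is non-negative, and it is bounded on the almost orthonormal basis $v_1^+,\dots,v_m^+$. Hence the scalar curvature at $h$ is at most $C(n)$. Since all sectional curvatures are at least $-1$, they are bounded from above as well.
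\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
The lower curvature bound is (P1). Assume that the rest of the statement fails for $\epsilon=1/i$ and $C=i$, at some point $y_i$ of the half ball and for some radius $r_i$. We may assume that $j$ does not depend on $i$. Multiply all distances by $i^{1/4}/r_i$. The rescaled spaces satisfy \eqref{eq: setting}. By Proposition \ref{prop: bound}, for large $i$, the original space is an orbifold near $y_i$, with curvature at most $C(n)\,i^{1/2}r_i^{-2}$ at $y_i$. If the fiber over $y_i$ is connected, it has the required dimension. This is a contradiction.
\end{proof}

In the situation of Corollary \ref{cor: limit}, fix $r$ so small that $B_r(x)$ is $\frac{\epsilon r}2$-close to a Euclidean ball. Then Theorem \ref{thm: main} applies to $B_r(y_i)$ for large $i$, which proves the corollary.

\section{Bases of small diameter}\label{sec: small}

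Gromov's theorem holds for orbifolds, \cite{Gh}, \cite{Di}: a compact Riemannian orbifold is diffeomorphic to an infranil orbifold if $|\sec|\cdot\diam^2$ is smaller than a constant depending on its dimension.

\begin{proof}[Proof of Theorem \ref{thm: flat}]
We apply Theorem \ref{thm: main} with $r=1$ and $j=0$. If $\epsilon_n$ is small, then $Y$ is a compact Riemannian orbifold with $|\sec|\leq C$, hence an infranil orbifold $N/\Gamma$. We equip $N$ with the lifted metric.

Assume that the fibers are connected. Then $\dim H_q=m$ for all $q$. We claim that $P$ locally lifts to a topological submersion into $N$.

Let $L=P^{-1}(y)$ and let $\tilde y\in N$ lie over $y$. For $q\in L$, the map
$$D_qP:H_q\to T_yY=T_{\tilde y}N/\Gamma_{\tilde y}$$
is a transnormal submetry between spaces of the same dimension. By (P2) its fibers are discrete. By (P4) it lifts to a linear isometry $I_q:H_q\to T_{\tilde y}N$, unique up to the finite group $\Gamma_{\tilde y}$. Since $D_qP$ is continuous in $q\in L$, we can choose $I_q$ continuously on a small connected open subset $O\subset L$. By (P3), the map
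$$\exp_q(h)\mapsto\exp_{\tilde y}(I_qh),\qquad q\in O,\ h\in H_q\text{ small},$$
is a lift of $P$. In tubular coordinates it is the projection of a product onto a ball. This proves the claim.

Any other continuous local lift is constant on the connected fibers of this projection. Thus two lifts which are topological submersions locally differ by a local homeomorphism of $N$ that preserves all $\Gamma$-orbits, that is, by an element of $\Gamma$. The germs of such lifts therefore form a principal $\Gamma$-covering $\hat M\to M$.

The evaluation map $\hat M\to N$ is open and surjective. Its fiber over a point with trivial stabilizer is homeomorphic to a fiber of $P$, hence connected. Such points are dense, so different components of $\hat M$ have disjoint open images. Since $N$ is connected, so is $\hat M$. Hence $\pi_1(M)$ maps onto $\Gamma$.
\end{proof}

If $\dim Y>0$, then $\Gamma$ is infinite. This proves Corollary \ref{cor: gap}.

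\section{Submetries of Euclidean spaces}\label{sec: euclid}

In this section $P:\R^n\to Y$ is a transnormal submetry with connected fibers.

\subsection{An affine fiber}
The following soul argument is modelled on \cite{GW} and \cite{Bo}.

\begin{lem}\label{lem: affine}
Some fiber of $P$ is an affine subspace.
\end{lem}

\begin{proof}
Consider the family of non-empty, closed, convex, saturated subsets of $\R^n$ with compact image in $Y$. To see that it is not empty, fix $y\in Y$. For a ray $\gamma$ starting at $y$, the function
$$b_\gamma=\lim_{t\to\infty}\big(t-d_{P^{-1}(\gamma(t))}\big)$$
is basic and convex. Let $K$ be the set on which all $b_\gamma$ are non-positive. Minimizing geodesics of $Y$ lift to segments, so $P(K)$ is closed and convex. It contains $y$ but no ray starting at $y$. Hence it is compact.

Now let $K$ be a member of the family of smallest dimension. For $p\in K$, the normal cone
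$$N_p=\{h:d_K(p+h)=|h|\}$$
consists of horizontal vectors. The point $p$ lies in the relative interior of $K$ if and only if $N_p=-N_p$. Since $d_K$ is basic, (P2) and (P3) show that this condition depends only on $P(p)$. Thus the relative boundary $\partial K$ is saturated.

If $\partial K\neq\emptyset$, then $d_{\partial K}$ is a basic concave function on $K$. Its set of maxima is a member of the family of smaller dimension, which is impossible. Hence $K$ is an affine subspace. The restriction $P:K\to P(K)$ is a transnormal submetry with connected fibers and compact base. After rescaling, Corollary \ref{cor: gap} shows that $P(K)$ is a point.
\end{proof}

We write $\R^n=\R^k\times\R^d$, where $\R^k\times\{0\}=P^{-1}(y_0)$. For $v\neq0$, the curve $t\mapsto P(x,tv)$, $t\geq0$, is a ray starting at $y_0$. Since geodesics in $Y$ do not branch, two rays from $y_0$ which meet again coincide. Thus the maps $(x,v)\mapsto(x,tv)$, $t>0$, permute the fibers. By (P1) they preserve the regular set.

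Consequently, for all $a,b>0$, the same decomposition defines a transnormal submetry of the flat metric
$$g_{a,b}=a^{-1}dx^2+b^{-1}dv^2\,,$$
with the same regular set.

\subsection{Basic quantities}
By \cite[Theorem 1.5, Section 1.5.4]{LW}, the fibers of a transnormal submetry of Euclidean space are smooth, and the mean curvature vector of a connected regular fiber projects to a single vector. The charts in (P1) then lift to smooth functions, so $P$ is a smooth Riemannian submersion over $Y_{reg}$.

\begin{lem}\label{lem: basic}
For $\xi\in\Hh$, the Hilbert--Schmidt norm of $W_\xi$ depends only on $DP(\xi)$.
\end{lem}

\begin{proof}
Let $f$ be a smooth function on an open subset of $Y_{reg}$, and put $F=f\circ P$, $\xi=\nabla F$. The Laplacian preserves basic functions, by the statement on the mean curvature. Bochner's formula shows that $|\nabla^2F|^2$ is basic. The horizontal block of $\nabla^2F$ is $\nabla^2f$. By O'Neill's formula, each mixed block has squared norm $\frac13\Ric(\nabla f,\nabla f)$. Therefore
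$$|W_\xi|^2=|\nabla^2F|^2-|\nabla^2f|^2-\tfrac13\Ric(\nabla f,\nabla f)$$
is basic.
\end{proof}

We now regard $\Hh$ as the bundle of covectors which vanish on the regular fibers. Its points are written $\zeta=(x,v,\alpha,\beta)$, with $\alpha\in\R^k$ and $\beta\in\R^d$. This bundle and the natural submersion $\kappa:\Hh\to T^*Y_{reg}$ do not depend on $a,b$. The fibers of $\kappa$ are copies of the fibers of $P$. Their tangent spaces are the isotropic spaces $\I_\zeta\subset\R^{2n}$, whose elements we write as $(\dot x,\dot v,\dot\alpha,\dot\beta)$. Since $a|\alpha|^2+b|\beta|^2$ factors through $\kappa$ for all $a,b>0$, so do $|\alpha|$ and $|\beta|$. The same holds for $|v|$.

Let $\mathcal G$ be the set of $l$-dimensional subspaces $\I\subset\R^{2n}$ on which $(\dot x,\dot v)$ is injective. Any $\I\in\mathcal G$ has a basis for which both the vectors $\dot x_\nu$ and the vectors $\dot v_\nu$ are pairwise orthogonal. For $b>0$ put
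$$\theta_b(\I)=\sum_\nu\frac{|\dot\alpha_\nu|^2+b\,|\dot\beta_\nu|^2}{|\dot x_\nu|^2+b^{-1}|\dot v_\nu|^2}\,.$$
This is the trace of one quadratic form with respect to another, so $\theta_b$ is well defined and continuous on $\mathcal G$. By Lemma \ref{lem: basic}, applied to $g_{1,b}$, the number $\theta_b(\I_\zeta)$ depends only on $\kappa(\zeta)$. As $b\to0$,
\begin{equation}\label{eq: expand}
\theta_b(\I)=\sum_{\dot v_\nu=0}\frac{|\dot\alpha_\nu|^2}{|\dot x_\nu|^2}+b\Big(\sum_{\dot v_\nu=0}\frac{|\dot\beta_\nu|^2}{|\dot x_\nu|^2}+\sum_{\dot v_\nu\neq0}\frac{|\dot\alpha_\nu|^2}{|\dot v_\nu|^2}\Big)+O(b^2)\,.
\end{equation}

Let $\I^0\subset\I$ be the subspace on which $\dot v=0$. Consider the annihilator of the projection of $\I$ to $\R^n$, and on it the eigenvalues of the form $|\alpha|^2$ with respect to $|\alpha|^2+|\beta|^2$. We call them the \emph{angles} of $\I$. They are continuous on $\mathcal G$, and exactly $k-\dim\I^0$ of them are non-zero. The angles of $\I_\zeta$ depend only on $\kappa(\zeta)$.

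\subsection{Recurrence}
The time-one map of the geodesic flow of $g_{a,b}$ is
$$\Phi^{a,b}(x,v,\alpha,\beta)=(x+a\alpha,v+b\beta,\alpha,\beta)\,.$$
By (P3) and Lemma \ref{lem: jac}, it descends to a diffeomorphism between open subsets of full measure in $T^*Y_{reg}$. This diffeomorphism is symplectic by \eqref{eq: omega}. Now set
$$T^t(x,v,\alpha,\beta)=(x+t\alpha,v,\alpha,\beta)\,.$$
Since $T^1=\Phi^{2,1}\circ(\Phi^{1,1})^{-1}$, the map $T^1$ descends to an almost everywhere defined, measure preserving bijection $\bar T$ of $T^*Y_{reg}$. It preserves the sets $\{|v|+|\alpha|+|\beta|\leq R\}$. These have finite measure, because balls in $Y$ have finite volume. By Poincar\'e's theorem, almost every point is recurrent under $\bar T$.

\begin{lem}\label{lem: rec}
For almost every $\zeta\in\Hh$ there is $\I_\infty\in\mathcal G$ such that $\dot\alpha=0$ on $\I_\infty$, and $\I_\infty$ has the same angles and the same values $\theta_b$ as $\I_\zeta$. Moreover, $\I_\infty$ contains every element of $\I_\zeta$ with $\dot\alpha=0$.
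\end{lem}

\begin{proof}
The Pl\"ucker coordinates of $T^t\I_\zeta$ are polynomials in $t$. Hence the limit $\I_\infty=\lim_{t\to\infty}T^t\I_\zeta$ exists in the Grassmannian. It is isotropic and invariant under all $T^t$. So, along with $(\dot x,\dot v,\dot\alpha,\dot\beta)$, it contains $(\dot\alpha,0,0,0)$. The symplectic product of these two vectors is $\pm|\dot\alpha|^2$. Thus $\dot\alpha=0$ on $\I_\infty$. Elements of $\I_\zeta$ with $\dot\alpha=0$ are fixed by $T^t$, so they lie in $\I_\infty$.

For almost every $\zeta$, we have $T^t\I_\zeta=\I_{T^t\zeta}$ for all integers $t$, and $\kappa(T^{t_i}\zeta)\to\kappa(\zeta)$ for some integers $t_i\to\infty$. Then $\theta_1(T^{t_i}\I_\zeta)$ is bounded. This means that $|(\dot\alpha,\dot\beta)|$ is bounded by a fixed multiple of $|(\dot x,\dot v)|$ on these spaces, so $\I_\infty\in\mathcal G$. The remaining claims follow from the continuity of $\theta_b$ and of the angles.
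\end{proof}

\begin{prop}\label{prop: alpha}
The map $\alpha:\Hh\to\R^k$ is constant on the fibers of $\kappa$.
\end{prop}

\begin{proof}
Put $D_p=V_p\cap\R^k$. Let $\Omega$ be the open and dense set of regular points near which $\dim D_p$ is constant. On $\Omega$, the distribution $D$ is smooth and integrable.

By Lemma \ref{lem: rec}, the constant term of \eqref{eq: expand} vanishes for almost all spaces $\I_\zeta$. By continuity, $\dot\alpha=0$ on $\I_\zeta^0$ for all $\zeta$ over $\Omega$. In other words, for every smooth basic function $F$, the restriction $dF|_{\R^k}$ is constant along the leaves of $D$. Since $D$ is the common kernel of these restrictions, its leaves are open subsets of affine spaces.

Let $w$ be a smooth local section of $D$. For small $t$ we have $F(p+tw(p))=F(p)$. Differentiate with respect to $p$. Since $dw$ takes values in $\R^k$, we obtain
$$dF_{p+tw(p)}=dF_p-t\,dF_p\circ dw_p\,.$$
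The right hand side is affine in $t$. Its norm is constant, because $|dF|$ is basic. Hence it is constant. Thus $\dot\beta=0$ on $\I_\zeta^0$ as well.

Now let $\zeta$ lie over $\Omega$ and satisfy Lemma \ref{lem: rec}. Then $\I_\zeta^0\subset\I_\infty^0$. The angles agree, so these two spaces have the same dimension and coincide. Therefore the coefficient of $b$ in \eqref{eq: expand} vanishes for $\I_\infty$, and hence for $\I_\zeta$. Together with the vanishing of the constant term, this gives $\dot\alpha=0$ on all of $\I_\zeta$.

By continuity, this holds for all $\zeta\in\Hh$. Since the fibers of $\kappa$ are connected, the proposition follows.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem \ref{thm: euclid}]
We first show that translations by vectors in $\R^k$ permute the fibers.

Let $L$ be a regular fiber. By Proposition \ref{prop: alpha}, the space $U\subset\R^k$ of values of $\alpha$ at a point $p\in L$ does not depend on $p$. Its orthogonal complement $D$ in $\R^k$ is everywhere tangent to $L$, so $L+D=L$.

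Since $T^1$ descends to $\bar T$, the set $L+\alpha$ lies in one fiber for almost all elements of $T^*Y_{reg}$, where $L$ and $\alpha$ are determined by the element. By continuity and the openness of $P$, this holds for all elements. Thus, for every regular fiber $L$ and every $x\in\R^k=D\oplus U$, the set $L+x$ lies in one fiber. Any two points of an arbitrary fiber are limits of pairs of points in regular fibers. So the same is true for all fibers, and our claim follows.

Hence $\R^k$ acts continuously by isometries on $Y$, fixing $y_0$. Let $\rho$ be the induced action on $\Sigma=\Sigma_{y_0}Y$, and let $Q:\R^d\to C(\Sigma)$ be the restriction of $D_{(0,0)}P$. By (P2), $Q$ is a conical transnormal submetry. As we have seen after Lemma \ref{lem: affine}, the map $\exp_{y_0}:C(\Sigma)\to Y$ is a bijection, and
$$P(x,v)=x\cdot P(0,v)=\exp_{y_0}(\rho(x)\cdot Q(v))\,.$$
This proves \eqref{eq: screw}.

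Now let $Q$ be any conical transnormal submetry and $\rho$ any continuous homomorphism. The level sets of \eqref{eq: screw} are the fibers of the composition of the submetry $\mathrm{id}\times Q$ with the quotient map of the proper isometric action
$$a\cdot(x,z)=(x+a,\rho(-a)z)$$
of $\R^k$ on $\R^k\times C(\Sigma)$. This composition is a submetry.

Each orbit of $\rho$ lies in a component of a stratum of $C(\Sigma)$, and $Q$ is a fiber bundle over such a component, \cite[Theorem 1.7]{KL}. Thus each level set of \eqref{eq: screw} is a fiber bundle over $\R^k$, whose fiber is a fiber of $Q$. In particular it is a manifold, and it is connected if and only if that fiber of $Q$ is connected. This proves both the connectedness of the fibers of $Q$ in the first part and the converse statement.
\end{proof}

\end{document}
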